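# The BCK predicate has almost linear, but not linear, non-redundancy

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An instance of CSP(R) is *non-redundant* if, for each constraint, some assignment violates that constraint and no other. Let NRD(R,n) be the largest number of constraints in a non-redundant instance on n variables. This quantity governs CSP sparsification [BG] and is closely tied to kernelization. A central problem is to determine which relations have linear or near-linear non-redundancy.

The main test case is the predicate of Bessiere, Carbonnel and Katsirelos [BCK], consisting of the non-identity permutations of three colours:
$$\mathrm{BCK}=\{021,102,120,201,210\}.$$
Up to renaming values in each coordinate, it is the case m=3 of the following family from [BGJLW1], defined for odd m≥3:
$$\mathrm{CYC}_m=\{(x,y,z)\in\mathbb Z_m^3: x+y+z=0,\ y-x\in\{0,1\}\},\qquad \mathrm{CYC}^*_m=\mathrm{CYC}_m\setminus\{000\}.$$
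The Boolean version BoolBCK, which goes back to [CJP], consists of the five non-identity 3×3 permutation matrices.

### Previous results

- For BCK, the bound o(n²) of [BCK] was improved to O(n^{3/2} log n) in [BG] and to O(n^{3/2}) in [BGJLW1]. The best bound is **O(n^{4/3})**, due to Brakensiek, Conlon, Guruswami, He, Nie, Sankar and Yu [BCG+].
- The known upper bounds are O(n^{m/(m−1)}) for CYC\*ₘ [BGJLW1] and O(n^{3/2} log^{5/2} n) for BoolBCK [BCG+].
- For all these predicates, only the trivial lower bound **Ω(n)** was known.
- Relations with a finite Mal'tsev extension have linear non-redundancy [BCK]. Brakensiek, Guruswami and Putterman [BGP] proved that a ternary relation with any Mal'tsev extension has a finite Abelian one. Whether linear non-redundancy forces such an extension was open.

### New results

**Theorem 1.** Let R be BCK, or CYC\*ₘ for an odd m≥3. There are c,C>0 such that, for large n,
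$$n(\log\log\log\log n)^{c}\ \le\ \mathrm{NRD}(R,n)\ \le\ n\,e^{C\sqrt{\log n}}.$$
Moreover, every instance has a sub-instance with the same solutions and at most $ne^{C\sqrt{\log n}}$ constraints, computable in polynomial time.

Thus the non-redundancy exponent of BCK is exactly 1, but its non-redundancy is not linear. The lower bound is a case of a complete classification. Call R⊆D³ *Abelian* if there are a finite Abelian group A and maps ηᵢ:D→A with
$$R=\{t:\eta_0(t_0)+\eta_1(t_1)+\eta_2(t_2)=0\}.$$

**Theorem 2.** A ternary relation R over a finite domain has NRD(R,n)=O(n) if and only if it is Abelian. Otherwise NRD(R,n)≥n(log log log log n)^c for some c=c(R)>0 and all large n.

This proves the conjectured Mal'tsev characterization of linear non-redundancy in arity three. Replacing each variable by three indicator variables gives NRD(BoolBCK,3n)≥NRD(BCK,n). So **BoolBCK is not linear either**. We do not determine its exponent, and we do not classify relations of higher arity.

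The upper bound comes from a theorem about determinants. Let P₀,P₁,P₂ be partitions of a finite set E, with n classes in total. A *cocycle* is a triple x=(x₀,x₁,x₂) of real functions on E such that xᵢ is constant on the classes of Pᵢ and x₀+x₁+x₂=0. The *bracket* of two cocycles is the function
$$[x,y]=x_0y_1-x_1y_0.$$
It is unchanged by a cyclic shift of the indices.

**Theorem 3.** The brackets span a subspace of $\mathbb R^E$ of dimension at most $ne^{O(\sqrt{\log n})}$.

This also settles the exponent in a problem of Frick and Superdock [FS]. They showed that the least number of vertices of a simplicial complex with fundamental group ℤᵈ is between Ω(d^{3/4}) and O(d).

**Corollary 4.** Every such complex has at least $d\,e^{-O(\sqrt{\log d})}$ vertices.

### Sources of the method

We start from the idea of Haviv and Rabinovich [HR]: encode colours by vectors so that the missing colour is an affine function of the others and the remaining condition is a determinant. Following Jansen and Pieterse [JP], one then keeps a basis of the resulting polynomials. A real encoding and a quadratic polynomial are also used in [BCG+]. Our new point is that these quadratic determinants span almost as little as linear polynomials do.

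The proof of Theorem 3 draws on Garland's method [G] and on the link between eigenvalue multiplicity and small non-expanding sets [ABS]. The lower bound uses the classical Magnus expansion and is inspired by walls [HW] and acyclic covers [O]. No result of these papers is needed in the proofs.

Logarithms are natural, and coordinates are indexed by ℤ₃.

## 2. Consequences of Theorem 3

**Proof of the upper bound in Theorem 1.** The argument treats the three coordinates separately, so it suffices to consider CYC\*ₘ.

Let ξ=e^{2πi/m}. Encode the values by vectors in ℂ=ℝ²:
$$u_0(x)=\xi^{2x+1},\qquad u_1(y)=\xi^{2y},\qquad u_2(z)=-(1+\xi)\xi^{-z}.$$
A nonzero vector is the sum of at most one unordered pair of unit vectors. So these three vectors sum to zero exactly when {2x+1,2y}={−z,1−z}. Since m is odd, this says
$$u_0(x)+u_1(y)+u_2(z)=0\iff(x,y,z)\in\mathrm{CYC}_m.\tag{1}$$

On CYCₘ put s=y−x∈{0,1}. Then det(u₀(x),u₁(y))=−(−1)ˢ sin(2π/m).

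The 2m tuples are the edges of a 2m-cycle on the x-values and y-values, and s alternates along this cycle. A function on these edges whose alternating sum is zero has the form a(x)+b(y). Apply this to $\mathbf 1_{000}-(-1)^s/(2m)$ and rescale. We obtain real functions a,b such that, on CYCₘ,
$$\det(u_0(x),u_1(y))+a(x)+b(y)=0\iff(x,y,z)\ne000.\tag{2}$$

Given an instance, let Z⊆ℝ^{3n} be defined by the equations $X_{u,0}+X_{v,1}+X_{w,2}=0$, one for each constraint e=(u,v,w). Keep at most 3n constraints whose equations define Z.

Next associate with e the polynomial
$$p_e=X_{u,0}Y_{v,1}-X_{v,1}Y_{u,0}+A_u+B_v,$$
viewed as a function of (X,Y,A,B)∈Z×Z×ℝⁿ×ℝⁿ. Let Pᵢ partition the constraints by their i-th variable. Elements of Z give cocycles, so by Theorem 3 the pₑ span a space of dimension at most $ne^{O(\sqrt{\log n})}$. Keep also a set of constraints whose polynomials form a basis. Both selections are made by Gaussian elimination over ℚ.

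Suppose an assignment φ satisfies all kept constraints. Define
$$X_{v,j}+iY_{v,j}=u_j(\varphi(v)),\qquad A_v=a(\varphi(v)),\qquad B_v=b(\varphi(v)).$$
By (1), X,Y∈Z, and hence every constraint receives a tuple of CYCₘ. By (2), the basis polynomials vanish, so all pₑ vanish. By (2) again, φ satisfies every constraint.

A non-redundant instance has no proper sub-instance with the same solutions, so the bound on NRD follows. ∎

**Proof of Corollary 4.** Let the complex have v vertices, and assume v≤d. Order the vertices. Partition the triangles a<b<c by their edges ab, bc and ac respectively. This uses at most 3v² classes.

A simplicial 1-cocycle α gives the cocycle (α(ab),α(bc),−α(ac)). The bracket of two of these is α∪β−β∪α, which represents twice their cup product. The map H²(π₁;ℝ)→H² is injective for every connected complex, so the cup products span a space of dimension $\binom d2$. Theorem 3 gives $\binom d2\le v^2e^{O(\sqrt{\log d})}$. ∎

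## 3. Proof of Theorem 3

Put N=|E|. Call (E,P₀,P₁,P₂) *free* if the brackets span $\mathbb R^E$. Freeness is preserved by restricting to a subset and by refining the partitions.

If the brackets span a space of dimension N′, some subset of size N′ is free. In a free system no two elements have the same three classes, so N≤n³. It therefore suffices to prove $N/n\le e^{O(\sqrt{\log N})}$ for free systems.

### 3.1 Regularizing the partitions

For a partition P, let P(e) be the class of e, and let P(T) be the union of the classes meeting T. Define
$$H(P)=\sum_{e\in E}\log\frac N{|P(e)|},\qquad I_P(T)=\frac1{|T|}\sum_{e\in T}\log\frac{|P(e)|}{|P(e)\cap T|}.$$
Jensen's inequality gives
$$I_P(T)\le\log(|P(T)|/|T|).\tag{3}$$

Splitting every class of P along T increases H(P) by $\sum_{p\in P}|p|\,h(|p\cap T|/|p|)$, where h is the binary entropy function. This increase lies between $|T|I_P(T)$ and $|T|(I_P(T)+1)$.

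Let γ=A/√(log N), where the absolute constant A is chosen below, and assume that N is large enough that γ≤1. Throughout, {i,j,k}=ℤ₃. Consider all choices of seven partitions such that:

- Qᵢ refines Pᵢ;
- Qᵢ and Qⱼ both refine Lₖ;
- every Lₖ refines G.

Fix a choice maximizing
$$\gamma H(G)+\gamma\sum_kH(L_k)-\sum_iH(Q_i).$$
Comparison with the choice Qᵢ=Pᵢ, Lₖ=G={E} gives
$$\frac1N\sum_e\sum_i\log\frac{|P_i(e)|}{|Q_i(e)|}\le4\gamma\log N.\tag{4}$$
For any nonempty T, we may split Qᵢ,Qⱼ,Lₖ along T, or split all seven partitions along T. Maximality therefore gives
$$\gamma I_{L_k}(T)\le I_{Q_i}(T)+I_{Q_j}(T)+2,\tag{5}$$
$$\gamma I_G(T)\le I_{Q_0}(T)+I_{Q_1}(T)+I_{Q_2}(T)+3.\tag{6}$$

View a class ℓ∈Lₖ as a bipartite multigraph. Its edges are its elements, and its vertices are the Qᵢ-classes and Qⱼ-classes inside it. The volume of a vertex set is the sum of its degrees. Put η=γ²/200.

**Lemma 5.** Let u be a real function on the vertices of ℓ, and let |∇u(e)| be its absolute difference across e.

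(a) If u≥0 and its support has volume at most |ℓ|, then $\sum_e|\nabla u(e)|\ge\eta\sum_v\deg(v)u(v)$.

(b) If $\sum_v\deg(v)u(v)=0$, then $\sum_e|\nabla u(e)|\ge\frac\eta2\sum_v\deg(v)|u(v)|$.

*Proof.* Let S be a vertex set of volume V≤|ℓ|, with φV edges leaving it. We claim that φ≥η, and may assume φ≤1/2.

The set T of edges inside S satisfies V/4≤|T|≤|ℓ|/2. Splitting along T increases γH(Lₖ) by at least γV(log 2)/4. By concavity, it increases H(Qᵢ)+H(Qⱼ) by at most Vh(φ)≤2V√φ. Maximality gives φ≥(γ log 2/8)²≥η.

Integrating over level sets proves (a). For (b), let M be a degree-weighted median of u, and apply (a) to the positive and negative parts of u−M. Then use $\sum\deg(v)|u(v)|\le2\sum\deg(v)|u(v)-M|$, which holds because u has mean zero. ∎

### 3.2 Large blocks have few harmonic cocycles

Fix B∈G, and consider cocycles on B with respect to Q₀,Q₁,Q₂. A cocycle is *elementary* if, for some k, it has xᵢ=f, xⱼ=−f and xₖ=0 with f constant on Lₖ-classes. It is *harmonic* if it is orthogonal in $\mathbb R^{3|B|}$ to all elementary cocycles.

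**Lemma 6.** If A is a sufficiently large absolute constant and |B|>√N, then the harmonic cocycles form a space of dimension at most |B|^{1/3}.

*Proof.* Suppose not. We will find a small set violating (6). All implicit constants are absolute.

*Step 1: a concentrated cocycle.* By its trace, the orthogonal projection onto the harmonic space has a diagonal entry a≥|B|^{−2/3}/3. The corresponding column x satisfies ‖x‖₂²=a≤‖x‖∞. Hence
$$\|x\|_2^2\le3|B|^{2/3}\|x\|_\infty^2.$$
Let Tₜ={e∈B: maxᵢ|xᵢ(e)|≥t}. Rescale x so that t¹²|Tₜ| is maximal at t=1, and put m=|T₁|. Then
$$|T_t|\le t^{-12}m\qquad(t>0).\tag{7}$$
In particular $\|x\|_\infty^{12}\le m\le|B|$, so
$$m\le\|x\|_2^2\le3|B|^{5/6}.\tag{8}$$

*Step 2: heavy classes.* Every e∈T₁ has two coordinates of absolute value at least 1/2. So for some k, the set
$$U=\{e\in T_1:|x_i(e)|,|x_j(e)|\ge1/2\}$$
has size at least m/3. Call ℓ∈Lₖ *heavy* if |U∩ℓ|≥e^{−23/γ}|ℓ|. Let Y be the union of the heavy classes, so that |Y|≤e^{23/γ}m.

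Suppose T=U∖Y had size at least m/6. Since Qᵢ(T) and Qⱼ(T) lie in $T_{1/2}$, (3), (5) and (7) would give
$$23\le\gamma I_{L_k}(T)\le2\log(6\cdot2^{12})+2<23.$$
Therefore |U∩Y|≥m/6.

*Step 3: the third coordinate is often large.* We claim that every heavy ℓ contains a set $J_\ell$ with
$$|J_\ell|\le2|T_{1/4}\cap\ell|,\qquad\sum_{e\in J_\ell}|x_k(e)|\ge\tfrac\eta2|U\cap\ell|.$$
Let u equal xᵢ on the Qᵢ-vertices of ℓ and −xⱼ on its Qⱼ-vertices. Then |∇u|=|xₖ|, and u has degree-weighted mean zero because x is harmonic.

If $|T_{1/4}\cap\ell|\ge|\ell|/2$, take $J_\ell=\ell$ and apply Lemma 5(b). Otherwise take $J_\ell=T_{1/4}\cap\ell$ and apply Lemma 5(a) to max(|u|−1/4,0). Every edge touching the support of this function lies in $J_\ell$, so the volume condition holds and the gradient vanishes outside $J_\ell$. This proves the claim.

The union J⊆Y of these sets satisfies |J|=O(m) and $\sum_J|x_k|\ge\eta m/12$. Also $\sum_Jx_k^2=O(m)$, by (7).

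Let τ be a sufficiently small constant multiple of η. The elements of J with |xₖ|≥τ then contribute at least ηm/24 to $\sum_J|x_k|$. By Cauchy–Schwarz, there are Ω(η²m) of them. At each, another coordinate has absolute value at least τ/2. After exchanging i and j if necessary, we obtain T⊆J with
$$|T|=\Omega(\eta^2m),\qquad |x_j|,|x_k|\ge\tau/2\ \text{ on }T.$$

*Step 4: the contradiction.* We have $Q_j(T),Q_k(T)\subseteq T_{\tau/2}$ and Qᵢ(T)⊆Y. By (3) and (7), the right side of (6) is at most
$$23/\gamma+O(\log(1/\eta))=O(1/\gamma).$$
On the other hand, |T|=O(m), so (8) gives
$$I_G(T)=\log(|B|/|T|)\ge\tfrac16\log|B|-O(1).$$
Thus log|B|=O(γ⁻²)=O(A⁻² log N). For large A this contradicts |B|>√N. ∎

### 3.3 Counting dimensions

Let r(M) be the maximum of 1 and all ratios N/n of free systems with N≤M. Suppose our system is free, and put $\kappa=e^{8\gamma\log N}$.

By (4) and Markov's inequality, there is a set E′ of size at least N/2 on which |Qᵢ(e)|≥|Pᵢ(e)|/κ for all i. Let $n_B$ count the classes of Q₀,Q₁,Q₂ meeting E′∩B. Then $\sum_Bn_B\le\kappa n$.

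If |B|≤√N, freeness gives $|E'\cap B|\le r(\sqrt N)\,n_B$.

If |B|>√N, write each cocycle on B as a harmonic cocycle plus a sum of elementary ones. For an elementary cocycle, say (f,−f,0), we have
$$[(f,-f,0),y]=fy_0+fy_1,$$
and fyᵢ is constant on Qᵢ-classes for i=0,1. Restricted to E′∩B, the brackets involving an elementary cocycle therefore span at most $n_B$ dimensions. By Lemma 6, brackets of two harmonic cocycles span at most |B|^{2/3} dimensions. So freeness gives $|E'\cap B|\le n_B+|B|^{2/3}$.

Summing over B yields N/2≤r(√N)κn+N^{5/6}. For large N, this implies
$$N/n\le4e^{8A\sqrt{\log N}}\,r(\sqrt N).$$
On iterating, the terms √(log N) form a geometric series. Hence $r(N)\le e^{O(\sqrt{\log N})}$, which proves Theorem 3. ∎

## 4. Proof of Theorem 2

### 4.1 Abelian relations

Suppose R is Abelian, with group A. Associate with the constraint (u,v,w) the vector $e_{u,0}+e_{v,1}+e_{w,2}\in\mathbb Z_{|A|}^{3n}$. Every assignment induces a homomorphism to A that kills exactly the vectors of the satisfied constraints. In a non-redundant instance, no vector can therefore lie in the subgroup generated by the others. So there are at most 3n log₂|A| constraints.

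For a tuple t, let $\chi(t)=\sum_ie_{i,t_i}\in\mathbb Z^{\mathbb Z_3\times D}$, and let Λ be the lattice generated by χ(R). If χ(t)∉Λ for all t∉R, then R is Abelian. Indeed, finitely many nonzero elements of $\mathbb Z^{\mathbb Z_3\times D}/\Lambda$ remain nonzero in some finite quotient. The converse is immediate.

In particular, CYC\*ₘ and BCK are not Abelian. The tuples of CYCₘ with y=x use each value once in each coordinate, and so do those with y=x+1. Hence χ(000)∈Λ. The lower bound in Theorem 1 thus follows from Theorem 2.

From now on, fix t\*∉R with χ(t\*)∈Λ. For every d≥2 we construct a non-redundant instance in which every variable has degree d. The instance will be transitive on constraints, so one witnessing assignment suffices. Implicit constants depend only on R.

### 4.2 A labelled polygon

A *polygon* is a triangulated polygon without interior vertices, whose vertices have types in ℤ₃, all different in each triangle. Its edges are *sides* or *diagonals*. The *colour* of an edge is the type missing from its ends. A labelling of the triangles by tuples is *consistent* if triangles sharing an edge of colour c agree in coordinate c.

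A *state tree* is a finite rooted tree with edges coloured by ℤ₃. Each node, or *state*, carries a tuple of R, and the ends of an edge of colour c agree in coordinate c.

**Lemma 7.** There are a state tree, a consistently labelled polygon Δ, and a state σ(u) for every side u, with these properties.

1. One triangle, the *root triangle*, has label t\*. All other labels are in R.
2. If u has colour c, the tuple of σ(u) agrees with the label of u's triangle in coordinate c.
3. There are distinct *jump vertices* aⱼ,aⱼ′ (1≤j≤J), and states sⱼ,sⱼ′ carrying the same tuple. Going around the boundary, the state changes from sⱼ to sⱼ′ at aⱼ, and from sⱼ′ to sⱼ at aⱼ′.
4. At any other vertex, of type t say, the two sides have equal states or states joined by an edge of colour other than t.
5. Each boundary neighbour of a jump vertex, called a *tip*, lies in just one triangle and has equal states on its two sides. Neither it nor its other boundary neighbour is a jump vertex.

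*Proof.* Since χ(t\*)∈Λ, there are two lists of tuples with equal χ-sums, where t\* occurs once in the first list and all other entries are in R. For each c, match the two lists by edges of colour c joining tuples that agree in coordinate c. Let Q be the component of t\* in this cubic bipartite multigraph.

A *face* is a cycle alternating between colours c and c+1. Orient it so that its c-edges go from the first list to the second. Every edge lies on two faces, in opposite directions.

Let $q_c$ be the c-neighbour of t\*. Deleting t\* from its three faces gives walks $F_c$ from $q_c$ to $q_{c+1}$, where $F_c$ avoids colour c+2. Start with the closed walk F₀F₁F₂, and splice in the other faces one at a time at vertices already visited. Since Q is connected, all faces get used. The resulting walk visits all of Q−t\* and traverses each of its edges once in each direction.

We lay this walk around a polygon. Each side will carry a vertex of Q−t\* satisfying property 2. Each polygon vertex of type t will carry a walk avoiding colour t, from the value on its preceding side to the value on its following side. Begin with one triangle labelled t\*, whose sides carry the $q_c$ and whose vertices carry the $F_c$. Two operations preserve these conditions.

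- **Attach.** On a side carrying q, attach a triangle labelled by the tuple of q. Both new sides carry q, and the new vertex carries the empty walk.
- **Shift.** If the last step at a vertex has the colour of the following side, move that step to the next vertex and update the value on the side.

Attaching once or twice after a vertex gives the following side either of its two possible colours, with a new vertex at its far end. We can therefore spread out the walk until every vertex carries at most one step. Every visited q is then carried by a side.

To splice in a face through q that avoids colour t, attach a triangle on such a side and insert the face at the type-t vertex of that triangle. Repeating this lays out the whole walk.

Now take a rooted spanning tree of Q−t\*. For the j-th edge outside it, say qq′ of colour c, attach a new leaf sⱼ to q by an edge of colour c. Give it the tuple of q′, and put sⱼ′=q′. This is the state tree.

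Replace the step q→q′ by the step q→sⱼ followed by a jump sⱼ→sⱼ′, and treat the reverse step symmetrically. A jump can be shifted across any side, because it does not change the tuple. Spread out again until each vertex carries at most one step or jump. Finally, attach a triangle to every side, and then do so once more. This gives property 5. ∎

We also regard Δ as its incidence tree, whose nodes are the triangles, diagonals and sides. The *fan* of a vertex v is the path formed by the edges and triangles containing v.

Call the four sides at aⱼ and aⱼ′ *j-special*. Define two kinds of subtree:

- β₀ consists of all triangles and diagonals.
- For j≥1, βⱼ is the smallest subtree containing the root triangle and the j-special sides. It contains the fans of aⱼ and aⱼ′.

### 4.3 The instance

A *system* is a connected bipartite graph on *constraints* and *variables*, with edges coloured by ℤ₃. Each constraint has one edge of each colour. Each variable has d edges, all of one colour. A *t-link* is a component obtained by deleting the variables of colour t. Each edge lies in two links.

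An assignment is the same as a labelling of the constraints by tuples such that constraints sharing a variable of colour c agree in coordinate c.

A walk is *reduced* if it never immediately backtracks. Its *reduction* is obtained by cancelling backtracks.

**The base K₀.** Build a tree over β₀, called a *tile*, as follows. Start with one constraint over the root triangle. For each constraint, and each diagonal of its triangle leading away from the root, add an adjacent variable over that diagonal. Join this variable to d−1 new constraints over the next triangle. The tile has λ=d^{O(1)} edges, with λ≥d, and diameter δ=O(1).

Take d copies of the tile. For each side u and each tile constraint over u's triangle, join the d copies of that constraint to a new variable over u. This gives a system K₀ with a colour-preserving map ρ:K₀→Δ.

We also write ρ for the induced map on any cover of K₀. Each link maps into one fan, and the components of ρ⁻¹(β₀) are tiles.

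Let H≥1 bound the height of the state tree. Let b₀=d^{O(1)} bound the number of edges within distance δ of an edge in any system. Put
$$b=b_0+3d+2\lambda,\qquad g=2^{2H}(4H+b)=d^{O(1)}.$$

**A transitive cover K₁.** Let $\mathbb Z_d*\mathbb Z_d*\mathbb Z_d$ act on the right on two finite sets.

- On the constraints of K₀, the c-th factor cyclically permutes the constraints at each variable of colour c.
- On reduced words with at most g syllables, a factor acts by multiplication on those of its cosets that lie entirely in this set. It fixes the other words.

Let Γ be the image of the combined action. The constraints of K₁ are the elements of Γ, and its variables are the left cosets of the three factors.

The first action shows that K₁ covers K₀. In the second, every nontrivial reduced word with at most g syllables moves the empty word, so K₁ has girth greater than g. Left multiplication is transitive on constraints.

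For the next two covers we use a standard construction. Label the edges of a finite connected graph by involutions in a finite group. There is then a finite connected regular cover in which a walk is closed exactly when its projection is closed and has label product 1.

**The homology cover K₂.** Label the edges of K₁ by distinct basis vectors over 𝔽₂. A walk in K₂ is closed exactly when its projection is closed and uses each edge an even number of times.

**The final cover K.** Take the associative 𝔽₂-algebra with a non-commuting generator $X_\varepsilon$ for each edge ε of K₂, subject to these relations:

- $X_\varepsilon X_{\varepsilon'}=0$ if ε and ε′ lie in a common link or are within distance δ;
- every monomial of degree greater than 2H is zero.

The surviving monomials form a basis. Label ε by the involution $1+X_\varepsilon$, and let K be the resulting cover.

A bar denotes projection from K to K₂. For a walk w in K or K₂, let μ(w) be its label product. Let odd(w) be the set of edges of K₂ that it uses an odd number of times. The linear part of μ(w) is $\sum_{\varepsilon\in\mathrm{odd}(w)}X_\varepsilon$. If w lies in a link or a tile, then μ(w) has no higher terms.

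The closedness conditions defining K₂ and K are invariant under colour-preserving automorphisms. These automorphisms therefore lift, and **K is transitive on constraints**.

### 4.4 Walls and the core

Fix a constraint e of K over the root triangle. For 0≤j≤J, let the *wall* Wⱼ be the component of ρ⁻¹(βⱼ) containing e. Thus T=W₀ is a tile. The *core* is C=⋃ⱼWⱼ. A variable in a wall has all its edges in that wall.

**Lemma 8.**

(a) In K₂ or K, a reduced walk of length at most g between two nodes of a link stays in that link. The same holds for $\bar W_j$ in K₂ and Wⱼ in K.

(b) Distinct links of K₂ share at most d edges.

(c) A link of K₂ not contained in $\bar W_j$ shares at most λ edges with it.

(d) If i≠j, then $\bar W_i\cap\bar W_j\subseteq\bar T$.

*Proof.* Each of these subgraphs of K₂ is a component Ũ of the preimage of a subgraph U of K₁. Two walks in K₂ with the same ends use each edge of K₁ with the same parity.

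A reduced walk of length at most g projects to a path in K₁. If its ends are in Ũ, comparison with a walk inside Ũ shows that this path lies in U. This proves (a) in K₂, and lifting proves it in K.

Suppose next that U∩V is a forest. Two nodes of Ũ∩Ṽ are joined by a walk in Ũ and by a walk in Ṽ. Their common set of odd edges in K₁ lies in U∩V. It is therefore the path in that forest between the projected ends, and its lift joins the two nodes. So Ũ∩Ṽ is empty or connected, and it projects injectively into a component of U∩V.

For (b), distinct t-links are disjoint. For links of different types, the forest consists of stars with d edges.

For (d), the forest lies in the tiles, since βᵢ∩βⱼ⊆β₀. The intersection is connected and contains ē.

For (c), let the link lie over the fan of v. If βⱼ contains this fan, the link is contained in $\bar W_j$ or disjoint from it. If the intersection of βⱼ with the fan contains no side, its preimage lies in the tiles. In the remaining case v is a tip, and the intersection is one side and one triangle. Its preimage consists of stars with d edges. ∎

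The next lemma says that a bounded number of links cannot create a shortcut between parts of the core.

**Lemma 9.** Let $w=f_0w_1f_1\cdots w_kf_k$ be a walk in K with both ends in C. Suppose each wᵢ lies in a link ℓᵢ, the fᵢ have total length at most L, and
$$k\le2H,\qquad 2^k(L+b)\le g.$$
Then each wᵢ can be replaced by a walk in ℓᵢ with the same ends, so that the reduction of the resulting walk lies in C.

Moreover, Wᵢ∩Wⱼ⊆T whenever i≠j.

*Proof.* Let w start in the wall W and end in the wall W′. Assume that the fᵢ are reduced. We induct on k.

*The case k=0.* If W=W′, apply Lemma 8(a). Otherwise delete the longest initial segment in W, and then the longest final segment in W′. By Lemma 8(a), the remaining walk f, from u∈W to v∈W′, projects to a walk with no edge in $\bar W\cup\bar W'$.

Choose walks p in W from e to u, and p′ in W′ from e to v. Then
$$\mu(p)=\mu(p')\mu(f)^{-1}.$$
The left side uses only generators from $\bar W$. The right side uses only generators from $\bar W'\cup\bar f$. By Lemma 8(d), μ(p) thus uses only generators from $\bar T$.

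Any product of two such generators vanishes. So μ(p) has no terms of degree above one, and odd(p)⊆$\bar T$. It follows that odd(p) is the path in $\bar T$ from ē to ū, and that this path has label product μ(p). Its lift from e ends at u, so u∈T.

Likewise v∈T, and f lies in T by Lemma 8(a). Applied to an empty walk, this argument proves the last assertion of the lemma.

*The case k≥1.* In three situations we can reduce k.

1. **Some |odd(wᵢ)| is at most L+b.** By the girth bound, odd(wᵢ) is a path, possibly empty, in $\bar\ell_i$ between the projected ends. It has the same label product as wᵢ. Replace wᵢ by its lift and count it among the fixed pieces f. This at most doubles L+b.

2. **Some $\bar\ell_i=\bar\ell_{i+1}$.** By Lemma 8(a), fᵢ lies in ℓᵢ and ℓᵢ=ℓᵢ₊₁. Treat wᵢfᵢwᵢ₊₁ as one piece. If induction replaces it by p, keep wᵢ and replace wᵢ₊₁ by (wᵢfᵢ)⁻¹p.

3. **Either $\bar\ell_1\subseteq\bar W$ or $\bar\ell_k\subseteq\bar W'$.** In the first case, Lemma 8(a) shows that f₀w₁ lies in W, and we apply induction to the rest. The second case is symmetric.

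Suppose none of these applies. Successively choose εᵢ∈odd(wᵢ) so that:

- εᵢ lies on no projected fixed piece;
- $\varepsilon_i\notin\bar\ell_{i+1}$ if i<k;
- $X_{\varepsilon_{i-1}}X_{\varepsilon_i}\ne0$ if i>1;
- $\varepsilon_1\notin\bar W$ and $\varepsilon_k\notin\bar W'$.

By Lemma 8, these conditions exclude at most L, d, b₀+2d and 2λ edges respectively. For the third count, note that both links through εᵢ₋₁ differ from $\bar\ell_i$. Since |odd(wᵢ)|>L+b, the choices are possible.

The monomial $X_{\varepsilon_1}\cdots X_{\varepsilon_k}$ is nonzero and has coefficient 1 in μ(w). To see this, set the generators on the fixed pieces to zero. What remains is a product of k factors of degree at most one, and the i-th contains $X_{\varepsilon_i}$.

But μ(w)=μ(p)⁻¹μ(p′) for walks p in W and p′ in W′ starting at e. Every nonconstant monomial of this product starts with an edge of $\bar W$ or ends with an edge of $\bar W'$. This contradicts the choice of ε₁ and εₖ. ∎

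### 4.5 Labelling the core

The sets T and Wⱼ∖T (j≥1) partition the nodes of the core. Give each constraint of T the label of its triangle. Give each constraint of Wⱼ∖T the common tuple of sⱼ and sⱼ′.

These labels agree at every core variable. The only variables joining different parts lie over special sides, and there Lemma 7(2) applies. Only e has label t\*.

An *exit* is an edge from a core constraint to a variable outside the core. We give each exit a state.

**Exits from T.** Such an exit lies over a side u. This side is not special: if it were j-special, the path in T from e to the constraint, followed by the exit, would lie in Wⱼ. Give the exit state σ(u).

**Exits from Wⱼ∖T.** The vertices aⱼ,aⱼ′ divide the boundary into two arcs. One begins and ends with state sⱼ, and the other with state sⱼ′. For a vertex v inside an arc, let σⱼ(v) be that state.

The exit lies over an edge u∉βⱼ. This edge contains neither aⱼ nor aⱼ′, and it does not separate them, because βⱼ is connected and contains both fans. So σⱼ takes the same value at both ends of u. Give the exit that state.

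In both cases, the tuple of the exit's state agrees with the label of its constraint in the exit's colour.

Write s≼s′ if s lies on the path from the root of the state tree to s′. The *colour* of a non-root state is the colour of its parent edge. Let $s^{(t)}$ be the deepest state ≼s that is the root or has colour t. States joined by an edge of colour other than t have the same $s^{(t)}$.

**Lemma 10.** Suppose two exits have colours other than t, and their constraints are joined by a walk in C avoiding colour t. Then their states s,s′ satisfy $s^{(t)}=s'^{(t)}$.

*Proof.* The walk and both exits lie over the fan of one vertex v of type t.

If all constraints on the walk lie in one Wⱼ∖T, both states equal σⱼ(v). If they all lie in T, the exits lie over non-special sides at v, and Lemma 7(4) applies.

Otherwise v is an end of a j-special side, for a unique j, and all the constraints lie in T∪Wⱼ. No exit from T∪Wⱼ lies over an edge at aⱼ or aⱼ′. So v is a tip, and by Lemma 7(5) both states equal σⱼ(v). ∎

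### 4.6 Extending the labelling

Let $\pi_c(s)$ be the parent of s if s has colour c, and s otherwise.

An *outer walk* starts with an exit, never returns to C, and ends at a constraint. At its first constraint outside C, its state is that of the exit. Each later passage through a variable of colour c applies $\pi_c$ to the state.

**Lemma 11.**

(a) Outer walks ending at the same constraint have ≼-comparable final states.

(b) Let an exit with state s lead to the variable u. Every other constraint y at u lies outside C, and every outer walk ending at y has final state ≼s.

*Proof.* Consider the universal cover of K, which is a tree. Fix one component $\tilde C$ of the preimage of C. For a constraint y outside $\tilde C$, define κ(y) by applying the state rule along the unique path from $\tilde C$ to y.

Two facts hold for constraints y,y′ outside $\tilde C$.

1. If they share a variable of colour c, then κ(y) and κ(y′) are equal or joined by an edge of colour c.
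2. If they lie in the same t-link, then $\kappa(y)^{(t)}=\kappa(y')^{(t)}$.

The first is immediate from the definition. For the second, follow the path from y to y′. Use the first fact outside $\tilde C$, and use Lemma 10 where the path crosses $\tilde C$.

Now take an outer walk in K with non-root final state. Regard its first two edges, and each two-edge passage that changes the state, as fixed pieces. On each remaining piece the state is constant. If that state has colour t, the piece lies in a t-link. There are at most H link pieces, and the fixed pieces have total length at most 2H.

Replace the link pieces by arbitrary walks in the same links with the same ends, and lift the result starting in $\tilde C$. The ends of the link pieces lie outside $\tilde C$, because their projections lie outside C. We claim that at each of these ends y, the state s of the original walk satisfies
$$s\preceq\kappa(y).\tag{9}$$

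At the first one, equality holds. If s has colour t, then s≼κ(y) is equivalent to $s\preceq\kappa(y)^{(t)}$, so fact 2 preserves (9) along a link piece. At a fixed passage, s moves to its parent while κ moves by at most one edge, so (9) is again preserved.

For (a), we may assume that neither final state is the root. Concatenate one walk with the reverse of the other, and apply Lemma 9 with L=4H. The modified walk reduces to a walk in C, so its lift both starts and ends in $\tilde C$. Applying (9) to its two halves shows that both final states are ≼ the same state. They are therefore comparable.

For (b), let x be the core constraint of the exit. If y were in C, the walk x,u,y would contradict Lemma 9 with k=0. Given an outer walk to y with non-root final state, append the passage y,u,x and apply Lemma 9. In the lift, y is joined to $\tilde C$ through the given exit, so κ(y)=s. Now (9) finishes the proof. ∎

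For each constraint y outside C, let s(y) be the deepest final state of an outer walk ending at y. It is well defined by Lemma 11(a) and the connectedness of K. Label y by the tuple of s(y), which belongs to R. It remains to check agreement at variables outside C.

At a variable incident with an exit, Lemma 11(b) shows that all other constraints receive exactly the state of that exit. So the labels agree there.

At any other variable, of colour c say, consider two constraints with states s≠s′. Extending outer walks across this variable gives
$$\pi_c(s)\preceq s',\qquad\pi_c(s')\preceq s.$$
By symmetry assume $s\not\preceq s'$. Then s has colour c, and its parent p satisfies p≼s′. If s′≠p, then also $s'\not\preceq s$. In that case s′ has colour c and its parent is ≼s, so its parent is p. Either way, s and s′ are connected by edges of colour c, and their tuples agree in coordinate c.

We have constructed an assignment of K that violates e and no other constraint.

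### 4.7 Conclusion

By transitivity, K is non-redundant. If it has $n_d$ variables, it has $dn_d/3$ constraints.

The two sets on which Γ acts have size at most exp(d^{O(1)}). So |K₁|≤exp exp(d^{O(1)}). Each of the next two covers costs at most one more exponential, giving
$$n_d\le\exp\exp\exp\exp(d^{O(1)}).$$

For large n, take d=⌊(log log log log n)^{c′}⌋, with c′>0 small enough that $n_d\le n$. The disjoint union of $\lfloor n/n_d\rfloor$ copies of K is non-redundant, since the other copies can be satisfied by labelling all their constraints with one tuple of R. It has at least dn/6 constraints. This proves Theorem 2 with any c<c′, and completes the proof of Theorem 1. ∎
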